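# Planelike structure of long-range minimizers in periodic media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the minimizers of ferromagnetic energies whose interactions decay like $|x-y|^{-n-s}$, $s\in(0,1)$, in a periodic medium with measurable coefficients. The setting includes the long-range Ising model, nonlocal perimeters and nonlocal Allen–Cahn energies.

In the plane, every nonconstant minimizer has its interface in a strip of universal width and never crosses its integer translates. This is a long-range form of the Morse–Hedlund theorem, and it answers Bangert's question on self-intersections for these energies. In particular, we determine all ground states of the planar long-range Ising model in this range of decay.

In every dimension, minimizers that are flat at infinity are planelike. For periodically modulated fractional kernels, all nonconstant minimizers are planelike when $n\le7$ and $s$ is close to $1$.

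## 1. Introduction

### 1.1. Long-range energies in a periodic medium

Let $n\ge2$ and $s\in(0,1)$. Let $X$ be either $\mathbb R^n$ with Lebesgue measure, or the lattice $q^{-1}\mathbb Z^n$, $q\in\mathbb N$, with mass $q^{-n}$ at each site. We consider

$$
\mathcal E(u;U)=\frac14\iint_{X^2\setminus(X\setminus U)^2}K(x,y)|u(x)-u(y)|^2\,dx\,dy+\int_UW(x,u)\,dx,\tag{1.1}
$$

where $K$ and $W$ are $\mathbb Z^n$-periodic. There are two cases.

* In the *sharp* case, admissible functions take the values $\pm1$ and $W=0$. This is the long-range Ising model on the lattice, and a nonlocal perimeter on $\mathbb R^n$.
* In the *diffuse* case, admissible functions take values in $[-1,1]$ and $W$ is a double-well potential.

A *minimizer*, or ground state, is an admissible $u$ such that, for every ball $B$, we have $\mathcal E(u;B)<\infty$ and $\mathcal E(u;B)\le\mathcal E(v;B)$ for all admissible $v$ equal to $u$ outside $B$.

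### 1.2. Planelike minimizers and Bangert's problem

With $\kappa$ as in Subsection 1.3, we call $u$ *planelike*, with normal $\omega\in S^{n-1}$ and width $M$, if for some $b\in\mathbb R$

$$
u\ge1-\kappa\ \text{ a.e. in }\{\omega\cdot x>b+M\},\qquad u\le-1+\kappa\ \text{ a.e. in }\{\omega\cdot x<b-M\}.
$$

We say that $u$ has *no self-intersections* if, for each $k\in\mathbb Z^n$, either $u(\cdot+k)\ge u$ a.e. or $u(\cdot+k)\le u$ a.e. In a periodic medium these two properties replace one-dimensional symmetry.

Planelike minimizers with any prescribed normal were constructed for local energies by Moser [Mo], Caffarelli and de la Llave [CL] and Valdinoci [V]. For long-range energies they were constructed by Cozzi and Valdinoci [CV1, CV2] and, for the Ising model, by Cozzi, Dipierro and Valdinoci [CDV].

The converse problem is whether there are other minimizers. For minimizing geodesics on a two-torus there are none, by the theorem of Morse and Hedlund [M, H]. Bangert [B] raised the question of self-intersections for Moser's functionals. He excluded them for minimizers at bounded distance from a plane with rationally independent normal. His question is a periodic counterpart of De Giorgi's conjecture; see [JV].

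For $s\in(0,1)$, the rigidity theorems known to us concern homogeneous media. Planar minimizers of fractional perimeters are half-planes [SV1, CSV]. Dipierro, Serra and Valdinoci [DSV] proved that asymptotically flat solutions of nonlocal Allen–Cahn equations are one-dimensional. These proofs use arbitrarily small translations and regular kernels, and [DSV] also uses an explicit one-dimensional profile. None of these is available in (1.1). To our knowledge the converse problem has been open for all three models, even in the plane.

### 1.3. Quantitative assumptions on $K$ and $W$

The kernel is measurable, $K(x,x)=0$, and for $x\neq y$ and $k\in\mathbb Z^n$

$$
K(x,y)=K(y,x)=K(x+k,y+k),\qquad \lambda\le K(x,y)|x-y|^{n+s}\le\Lambda,\tag{H1}
$$

where $0<\lambda\le\Lambda$. In the diffuse case, $W(x,t)$ is measurable and $\mathbb Z^n$-periodic in $x$ and $C^2$ in $t\in[-1,1]$. Moreover, for some $\kappa\in(0,1/2)$,

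$$
\lambda(1-t^2)^2\le W\le\Lambda(1-t^2)^2,\qquad |W_{tt}|\le\Lambda,\qquad W_{tt}\ge\lambda\ \text{ for }|t|\ge1-\kappa.\tag{H2}
$$

In the sharp case we set $\kappa=1/4$. These assumptions hold throughout. A constant is *universal* if it depends only on $n,s,\lambda,\Lambda,\kappa,q$.

### 1.4. Propagation of flatness

Put $\rho_0=2\sqrt n$. The two *phases* and the *interface* of $u$ are

$$
\Omega^\pm=\{z\in\mathbb R^n:\ \pm u\ge1-\kappa\text{ a.e. in }X\cap B_{\rho_0}(z)\},\qquad \Gamma=\mathbb R^n\setminus(\Omega^+\cup\Omega^-).
$$

We say that $u$ is *$(\omega,\theta,\ell)$-ordered* in $U\subset\mathbb R^n$ if

$$
\omega\cdot(y-x)<\theta|y-x|+\ell\qquad\text{for all }x\in U\setminus\Omega^-,\ y\in U\setminus\Omega^+.
$$

For small $\theta$, this says that the interface is a Lipschitz graph of slope about $\theta$, up to an error $\ell$. We say that $u$ is *$a$-flat* in $B_R(z)$ if it is $(\omega,0,aR)$-ordered there for some $\omega\in S^{n-1}$.

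**Theorem 1.1.** *There are universal constants $a_0,\gamma\in(0,1)$ and $\ell_0,C_0\ge\rho_0$, with $C_0(a_0^\gamma+\ell_0^{-\gamma})\le1/4$, for which the following holds.*

*Let $u$ be a minimizer that is $(\omega,0,aR)$-ordered in $B_R(z)$, with $0<a\le a_0$. Then, for every $\ell\ge\ell_0$, it is $\big(\omega,\,C_0(a^\gamma+\ell^{-\gamma}),\,\ell\big)$-ordered in $B_{R/2}(z)$.*

Thus flatness at one large scale controls the interface down to a fixed multiple of the period.

### 1.5. Planelike structure of asymptotically flat minimizers

**Theorem 1.2.** *Let $n\ge2$, and let $u$ be a minimizer such that, for some $\omega\in S^{n-1}$,*

$$
\liminf_{R\to\infty}R^{-n}\int_{B_R}|u-\operatorname{sign}(\omega\cdot x)|\,dx=0.
$$

*Then $u$ is planelike with normal $\omega$ and universal width. Moreover, $u(\cdot+k)\ge u$ a.e. for every $k\in\mathbb Z^n$ with $\omega\cdot k>0$.*

In particular, $u$ has no self-intersections when the components of $\omega$ are rationally independent. The flatness hypothesis cannot be dropped in all dimensions, since the Simons cone in $\mathbb R^8$ minimizes the fractional perimeter [dPW].

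### 1.6. Application to Bangert's problem in low dimensions

**Theorem 1.3** (Classification in the plane). *Let $n=2$. Every minimizer other than the constants $\pm1$ is planelike with universal width and has no self-intersections.*

**Corollary 1.4** (Ground states of the Ising model). *Let $X=\mathbb Z^2$ and $K(x,y)=J(x-y)$, where $J$ is even and comparable to $|\cdot|^{-2-s}$. A nonconstant $u:\mathbb Z^2\to\{\pm1\}$ is a ground state if and only if, for some $\omega\in S^1$ and $b\in\mathbb R$, it equals $\operatorname{sign}(\omega\cdot x-b)$ off the line $\{\omega\cdot x=b\}$ and is monotone along that line.*

By contrast, every monotone staircase bounds a ground state of the nearest-neighbour model.

**Theorem 1.5** (Higher dimensions). *Let $K(x,y)=A(x,y)|x-y|^{-n-s}$ for $x\ne y$, where $\lambda\le A\le\Lambda$ is $\mathbb Z^n$-periodic in each variable separately. Suppose that half-spaces are the only nontrivial entire minimizers of the $s$-perimeter in $\mathbb R^n$. Then every minimizer of (1.1) other than $\pm1$ satisfies the conclusion of Theorem 1.2 for some $\omega$.*

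The hypothesis on the $s$-perimeter holds for $n\le7$ and $s$ close to $1$, by [CRS, CaV]. For $n\ge3$ we do not decide whether $u$ can cross its translates by vectors $k\perp\omega$.

### 1.7. Overview of the proofs and organization of the paper

The guiding idea comes from [DSV]. When $s<1$, a definite amount of mass of the right sign, even at a distance, outweighs localization errors. One can therefore pass flatness from large scales to small ones with a summable loss in the normal, and then finish by sliding. We keep this scheme, but the comparison functions are now integer translates of the minimizer itself.

Section 2 replaces the nonlocal maximum principle of [DSV] by an inequality obtained by exchanging two minimizers on a set. The potential cancels in the exchange. The remaining favourable term is the one exploited in [SV1, CSV] and in nonlocal De Giorgi classes [Co].

Section 3 proves density and clean ball estimates. Such estimates are known [CRS, SV2, CV2]; we include a proof that covers all our models.

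Section 4 proves Theorem 1.1. At each step we halve the error $\ell$ and slightly narrow a cone of directions, as in Caffarelli's work on flat free boundaries [C]. Section 5 contains the sliding argument.

In Section 6 we count non-flat cubes. This gives an area bound of the kind proved in [CSV] for regular translation-invariant kernels. In Section 7 we adapt the translation argument of [SV1] to the plane, using unit steps at widely separated radii. Section 8 proves Theorem 1.5.

### Notation

* Balls and cubes are subsets of $\mathbb R^n$. Integrals and the measure $|\cdot|$ refer to their traces on $X$. The letters $c,C$ denote positive universal constants.
* We write $f_\pm=\max\{\pm f,0\}$ and
$$I(f,g)=\iint K(x,y)f(x)g(y),\qquad \langle f,g\rangle=\tfrac12\iint K(x,y)(f(x)-f(y))(g(x)-g(y)).$$
If $fg=0$, then $\langle f,g\rangle=-I(f,g)$.
* If $v-u$ has bounded support, $\mathcal E(v)-\mathcal E(u)$ means $\mathcal E(v;B)-\mathcal E(u;B)$ for any large ball $B$.
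* For $k\in\mathbb Z^n$ we put
$$w^k=u-u(\cdot+k),\qquad N_k=\{x:\ x\notin\Omega^-,\ x+k\notin\Omega^+\}.$$

The phases are closed, and $\pm u\ge1-\kappa$ a.e. on $\Omega^\pm$. Their distance is at least $\rho_0$, so a connected set that avoids $\Gamma$ lies in one phase. In particular, $N_k$ lies within distance $|k|$ of $\Gamma$.

Integer translates of minimizers are minimizers, and so are the constants $\pm1$. The assumptions are invariant under $u\mapsto-u$.

## 2. Competitors via exchange of two minimizers

Since $s<1$, (H1) gives, for $x\in X$, $d>0$ and $r\ge1$,

$$
\int K(x,y)\min\Big\{1,\frac{|x-y|}d\Big\}dy\le Cd^{-s},\qquad I(1_{B_r(z)},1_{B_r(z)^c})\le Cr^{n-s}.\tag{2.1}
$$

Let $\mathcal H$ be the class of bounded $f$ with $\iint_{B\times B}K|f(x)-f(y)|^2<\infty$ for all balls $B$. It contains minimizers, bounded Lipschitz functions and indicators of balls. It is closed under products and Lipschitz compositions. For $f,g\in\mathcal H$, one of which has bounded support, $\langle f,g\rangle$ converges absolutely.

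We shall use the weight $\eta_{z,d}(x)=\min\{1,(d/|x-z|)^{n+s}\}$. For $d\ge1$, and for all $d>0$ if $X=\mathbb R^n$, it satisfies

$$
\int K(x,y)|\eta_{z,d}(x)-\eta_{z,d}(y)|\,dy\le Cd^{-s}\eta_{z,d}(x).\tag{2.2}
$$

To see this, let $\rho=\max\{d,|x-z|\}$. If $|x-y|\le\rho/2$, the difference is at most $C\eta_{z,d}(x)|x-y|/\rho$, and (2.1) applies. The remaining $y$ contribute at most $C\rho^{-s}\eta_{z,d}(x)+C\rho^{-n-s}d^n$.

**Lemma 2.1.** *Let $u,v\in\mathcal H$ be admissible and $w=u-v$. Let $S$ be a bounded set such that $\phi=w1_S\in\mathcal H$. Then $u-\phi$ and $v+\phi$ are admissible, and*

$$
[\mathcal E(u-\phi)-\mathcal E(u)]+[\mathcal E(v+\phi)-\mathcal E(v)]=I(\phi,w-\phi).\tag{2.3}
$$

*Proof.* The two new functions are obtained by exchanging $u$ and $v$ on $S$, so the potential terms cancel. The other terms add up to $-\langle u,\phi\rangle+\langle v,\phi\rangle+\langle\phi,\phi\rangle=-\langle w-\phi,\phi\rangle$. Finally, $\phi(w-\phi)=0$. ∎

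**Lemma 2.2.** *Let $u,v$ be minimizers and $w=u-v$. For every ball $B$,*

$$
I(w_+1_B,w_-)\le I(w_+1_B,w_+1_{B^c}).\tag{2.4}
$$

*If $d\ge1$, and $\eta=\eta_{z,d}$ or $\eta=e^{-|x-z|/d}$, then*

$$
I(\eta w_+,w_-)\le C_1d^{-s}\int\eta w_+,\tag{2.5}
$$

*with $C_1$ universal.*

*Proof.* Take $S=B\cap\{w>0\}$ in (2.3). The left side is nonnegative, which gives (2.4). Now choose $B=\{\eta>t\}$ and integrate over $t\in(0,1)$:

$$
I(\eta w_+,w_-)\le\iint K(x,y)\,w_+(x)w_+(y)\,(\eta(x)-\eta(y))_+ .
$$

Since $|\nabla\log\eta|\le C/d$, we have $(\eta(x)-\eta(y))_+\le C\eta(x)\min\{1,|x-y|/d\}$. We conclude by (2.1) and $w_+\le2$. ∎

The next lemma controls $w_+$ inside the wells.

**Lemma 2.3.** *Let $u,v$ be minimizers, $w=u-v$ and $N=\{u>-1+\kappa\}\cap\{v<1-\kappa\}$. There is a universal $d_1\ge1$ such that, for $d\ge d_1$ and $\eta=\eta_{z,d}$,*

$$
\int\eta w_+\le C\int_N\eta w_+.\tag{2.6}
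$$

*If $v=u(\cdot+k)$, the same holds with $N_k$ in place of $N$.*

*Proof.* The last assertion follows from $N\subset N_k$, up to a null set. In the sharp case $w_+=0$ off $N$, so we consider the diffuse case.

For $\delta,\tau>0$ let $\beta(t)=\min\{t_+/\delta,1\}$, $G(t)=\int_0^t\beta$ and $\varphi=(\eta-\tau)_+$. Set $\zeta=\varphi\beta(w)$. The functions $u-t\zeta$ and $v+t\zeta$ are admissible for small $t>0$. Hence

$$
\langle w,\zeta\rangle+\int\big(W_t(x,u)-W_t(x,v)\big)\zeta\le0.
$$

By the convexity of $G$,

$$
(w(x)-w(y))(\zeta(x)-\zeta(y))\ge\big(G(w(x))-G(w(y))\big)(\varphi(x)-\varphi(y)).
$$

Using $0\le G(w)\le w_+$ and (2.2), we get $\langle w,\zeta\rangle\ge-Cd^{-s}\int\eta w_+$.

On $\{w>0\}\setminus N$, the values of $u$ and $v$ lie in the same well, so $W_t(x,u)-W_t(x,v)\ge\lambda w$. On $\{w>0\}\cap N$ this difference is at least $-\Lambda w$. Letting $\delta,\tau\to0$ gives

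$$
\lambda\int_{N^c}\eta w_+\le\Lambda\int_N\eta w_++Cd^{-s}\int\eta w_+.
$$

For large $d$ the last term can be absorbed. ∎

If $\Gamma=\varnothing$, then $u$ stays in one well. Comparing $u$ with the corresponding constant in Lemma 2.3 shows that $u\equiv1$ or $u\equiv-1$.

## 3. Decay estimates and clean balls

Let $u$ be a minimizer and, in this section, $w=1+u$. For a ball $B$, comparison with $u-w1_B$ gives

$$
\tfrac12\langle w1_B,w1_B\rangle+\int_BW(x,u)\le I(w1_B,w1_{B^c}).\tag{3.1}
$$

By (2.1), (H2) and the Cauchy–Schwarz inequality, every ball $B$ of radius $r\ge1$ therefore satisfies

$$
\iint_{B\times B}K|u(x)-u(y)|^2+\int_B(1-|u|)^2\le Cr^{n-s},\qquad \int_B(1-|u|)\le Cr^{n-s/2}.\tag{3.2}
$$

In the diffuse case on $\mathbb R^n$ we use one regularity result. Unconstrained minimizers of (1.1) with $|u|\le1$, a kernel as in (H1) and a bounded potential are Hölder continuous, with exponent and norm on unit balls depending only on the data [Co]. This applies here: if $W$ is extended by zero for $|t|>1$, truncation shows that $u$ minimizes without the constraint.

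**Lemma 3.1.** *There are universal $\theta_1>0$ and $R_1\ge2\rho_0$ such that, if $R\ge R_1$ and $|\{u>0\}\cap B_R(z)|\le\theta_1R^n$, then $u\le-1+\kappa$ a.e. in $B_{R/2}(z)$.*

*Proof.* Fix $x\in X\cap B_{R/2}(z)$ and set $T(d)=d^{-n}\int\eta_{x,d}\,w^2$.

*Step 1: a recursive inequality.* Let $d\ge1$ and $\eta=\eta_{x,d}$. The average over $t\in(0,1)$ of the right side of (3.1), with $B=\{\eta>t\}$, equals

$$
\tfrac12\iint K(y,y')\,w(y)w(y')\,|\eta(y)-\eta(y')|\le Cd^{n-s}T(d),
$$

by (2.2). So there is a ball $B\supset B_d(x)$ for which the left side of (3.1) is at most $Cd^{n-s}T(d)$.

Let $S=B\cap\{u>0\}$ and $S'=B\cap\{u>1/2\}$. The potential term gives

$$
\int_{B\setminus S'}w^2\le Cd^{n-s}T(d).
$$

For $y\in S$ we have $\int_{X\setminus S}K(y,y')\,dy'\ge c|S|^{-s/n}$, because half of the mass of $B_{C|S|^{1/n}}(y)$ lies outside $S$. Also $w1_B\ge3/2$ on $S'$ and $w1_B\le1$ off $S$. Thus, if $|S|>0$,

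$$
|S'|\,|S|^{-s/n}\le Cd^{n-s}T(d).
$$

If $|S'|\ge|S|/2$, this gives $|S|\le Cd^nT(d)^{n/(n-s)}$. Otherwise $|S|\le2\int_{B\setminus S'}w^2$.

The definition of $T$ gives $T(d/2)\le2^{-s}T(d)+2^nd^{-n}\int_{B_d(x)}w^2$. Combining these estimates,

$$
T(d/2)\le\big(2^{-s}+CT(d)^{s/(n-s)}+Cd^{-s}\big)T(d).\tag{3.3}
$$

In the sharp case on $\mathbb R^n$ we have $w=0$ on $B\setminus S'$, and (3.3) holds for all $d>0$ without the term $Cd^{-s}$.

*Step 2: iteration.* By (3.3) there are universal $\theta_0>0$ and $d_0\ge2$ such that $T(d/2)\le2^{-s/2}T(d)$ whenever $T(d)\le\theta_0$ and $d\ge d_0$. For $\sigma\in(0,1/2)$ with $\sigma R\ge1$, the hypothesis and (3.2) give

$$
T(\sigma R)\le C\sigma^{-n}(\theta_1+R^{-s})+C\sigma^s.
$$

We choose $\sigma$, and then $\theta_1$ and $R_1$, so that this is at most $\theta_0$. Iterating down to scale $d_0$ yields $\int_{B_1(x)}w^2\le CR^{-s/2}$.

For large $R_1$ this implies $w(x)\le\kappa$, directly on the lattice and by Hölder continuity in the diffuse case on $\mathbb R^n$. In the sharp case on $\mathbb R^n$ the iteration continues as $d\to0$, so $w=0$ at its Lebesgue points in $B_{R/2}(z)$. ∎

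**Lemma 3.2** (Clean balls). *There are universal $c_0,R_0>0$ such that, if $z\notin\Omega^\mp$ and $r\ge R_0$, then $B_r(z)\cap\Omega^\pm$ contains a ball of radius $c_0r$.*

*Proof.* By symmetry let $z\notin\Omega^-$. Lemma 3.1 gives $|\{u>0\}\cap B_{r/2}(z)|\ge cr^n$. Tile space by cubes of side $\sigma r$, with $\sigma$ small and $\sigma r$ large, and consider those meeting $B_{r/2}(z)$.

Suppose such a cube contains a point $y\in\Gamma$. By Lemma 3.1 and (3.2), both $\{u>1/2\}$ and $\{u<-1/2\}$ have measure at least $c(\sigma r)^n$ in $B=B_{\sigma r}(y)$. Hence

$$
\iint_{B\times B}K|u(x)-u(x')|^2\ge c(\sigma r)^{n-s}.
$$

These balls have bounded overlap, so by (3.2) there are at most $C\sigma^{s-n}$ such cubes. Their total measure is at most $C\sigma^sr^n$.

For a small universal $\sigma$, some other cube therefore meets $\{u>0\}$ in positive measure. It avoids $\Gamma$, so it lies in $\Omega^+$, and it is contained in $B_r(z)$. ∎

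## 4. Proof of Theorem 1.1

We first show that large-scale order forces $w^k$ to have negative mass near every point of $N_k$.

**Lemma 4.1.** *Let $\theta\in[0,1]$, $\ell\ge\rho_0$, $k\in\mathbb Z^n$ and $m\in\mathbb N$ satisfy $m(\omega\cdot k-\theta|k|)\ge3\ell$. Let $x\in X\cap N_k$ with $w^k(x)>0$, and suppose that $u$ is $(\omega,\theta,\ell)$-ordered in $B_{2m|k|}(x)$. Then*

$$
\int K(x,y)\,w^k_-(y)\,dy\ge c\,\ell^n\,m^{-1}(m|k|)^{-n-s}.
$$

*Proof.* Note that $m|k|\ge3\ell$. Every $y\in B_\ell(x+mk)$ satisfies $\omega\cdot(y-x)\ge\theta|y-x|+\ell$. Since $x\notin\Omega^-$, this ball lies in $\Omega^+$. Similarly, $x+k\notin\Omega^+$ implies $B_\ell(x+k-mk)\subset\Omega^-$.

For a.e. $y$ in the second ball,

$$
1\le u(y+(2m-1)k)-u(y)\le\sum_{i=0}^{2m-2}w^k_-(y+ik).
$$

Integrating gives $\int_{B_{2m|k|}(x)}w^k_-\ge c\ell^n/m$. The claim follows from (H1) and $w^k_-(x)=0$. ∎

The following is the main step.

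**Proposition 4.2.** *There are universal $p>1$ and $\varepsilon_0>0$ with the following property. Let $0<\varepsilon\le\varepsilon_0$, $0\le\theta\le1/2$ and $\ell\ge\varepsilon^{-p}$. If a minimizer $u$ is $(\omega,\theta,\ell)$-ordered in $B_R(z)$, then it is $(\omega,\theta+\varepsilon,\ell/2)$-ordered in $B_{R-\ell\varepsilon^{-p}}(z)$.*

*Proof.* Take $p=3+2n(n+s)/s^2$. Suppose that the smaller ball contains points $x_0\notin\Omega^-$ and $y_0\notin\Omega^+$ with

$$
\omega\cdot(y_0-x_0)\ge(\theta+\varepsilon)|y_0-x_0|+\ell/2.
$$

The hypothesis then forces $|y_0-x_0|<\ell/(2\varepsilon)$.

*Step 1: choice of a translation.* Let $r=\ell/16$, which is large if $\varepsilon_0$ is small. Lemma 3.2 provides balls

$$
B_{c_0r}(x_1)\subset\Omega^+\cap B_r(x_0),\qquad B_{c_0r}(y_1)\subset\Omega^-\cap B_r(y_0).
$$

Choose $k\in\mathbb Z^n$ with $|k-(y_1-x_1)|\le c_0r/2$. Then $|k-(y_0-x_0)|\le3r$, and so

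$$
|k|\le\ell/\varepsilon,\qquad \omega\cdot k-\theta|k|\ge\ell/8.
$$

Write $w=w^k$. The ball $B'=B_{c_0r/2}(x_1)$ lies in $N_k$, and $w\ge1$ a.e. on it.

*Step 2: the exchange inequality.* Set

$$
d=C_2\,\varepsilon^{-(n+s)/s}\ell,\qquad Z=N_k\cap B_{d/\varepsilon}(x_0),\qquad \eta=e^{-|x-x_0|/d},
$$

with a universal $C_2\ge1$ to be chosen. For small $\varepsilon_0$ we have $d/\varepsilon+48|k|\le\ell\varepsilon^{-p}$. Thus Lemma 4.1 applies with $m=24$ at each point of $X\cap Z$ where $w>0$. It gives

$$
\int K(x,y)w_-(y)\,dy\ge h:=c\,\varepsilon^{n+s}\ell^{-s}.
$$

Fix $C_2$ so that $C_1d^{-s}\le h/2$. Then (2.5) yields $\int_Z\eta w_+\le\frac12\int\eta w_+$, that is,

$$
\int_Z\eta w_+\le\int_{X\setminus Z}\eta w_+.\tag{4.1}
$$

*Step 3: contradiction.* The left side of (4.1) is at least $c\ell^n$, because $B'\subset Z$. Almost everywhere off $N_k$,

$$
w_+(x)\le(1-|u(x)|)+(1-|u(x+k)|).
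$$

By (3.2), this region contributes at most $Cd^{n-s/2}$ to the right side. The exterior of $B_{d/\varepsilon}(x_0)$ contributes at most $Cd^ne^{-1/(2\varepsilon)}$. Since $d\ge\ell\ge\varepsilon^{-p}$, we obtain

$$
1\le C\,\varepsilon^{-n(n+s)/s}\big(\varepsilon^{ps/2}+e^{-1/(2\varepsilon)}\big).
$$

By the choice of $p$, this is false for small $\varepsilon_0$. ∎

*Proof of Theorem 1.1.* Put $\gamma=1/(2p)$ and

$$
l_j=2^{-j}aR,\qquad \varepsilon_j=(l_j/R)^{1/(2p)}+l_j^{-1/p}.
$$

Let $J\ge0$ be the first index with $l_J\le\ell$. Then $l_j\ge\varepsilon_j^{-p}$, and

$$
\sum_{j<J}\varepsilon_j\le C_0(a^\gamma+\ell^{-\gamma}),\qquad \sum_{j<J}l_j\varepsilon_j^{-p}\le\sum_{j\ge0}(l_jR)^{1/2}\le C\sqrt a\,R.
$$

Choose $a_0$ small and $\ell_0$ large so that the first bound is at most $\min\{\varepsilon_0,1/4\}$ and the second is at most $R/2$. The theorem follows from $J$ applications of Proposition 4.2. ∎

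## 5. Proof of Theorem 1.2

It is convenient to work with the following form of the hypothesis:

$$
\text{for each }a>0\text{ there are arbitrarily large }R\text{ such that }u\text{ is }(\omega,0,aR)\text{-ordered in }B_R.\tag{5.1}
$$

**Proposition 5.1.** *A minimizer that satisfies (5.1) and has $\Gamma\ne\varnothing$ satisfies the conclusion of Theorem 1.2.*

*Proof. Step 1: sliding.* By Theorem 1.1 and (5.1), $u$ is $(\omega,2C_0\ell^{-\gamma},\ell)$-ordered in all of $\mathbb R^n$, for every $\ell\ge\ell_0$.

Fix $k\in\mathbb Z^n$ with $\omega\cdot k>0$. Choose $\ell$ so that $2C_0\ell^{-\gamma}|k|\le\omega\cdot k/2$, and then $m$ so that $m\,\omega\cdot k\ge6\ell$. Lemma 4.1 gives a number $h_k>0$ such that

$$
\int K(x,y)w^k_-(y)\,dy\ge h_k\qquad\text{on }X\cap N_k\cap\{w^k>0\}.
$$

For $\eta=\eta_{0,d}$ and $d\ge d_1$, (2.6) and (2.5) yield

$$
c\,h_k\int\eta w^k_+\le h_k\int_{N_k}\eta w^k_+\le I(\eta w^k_+,w^k_-)\le C_1d^{-s}\int\eta w^k_+.
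$$

The integrals are finite. Taking $d$ large shows that $w^k_+=0$, that is, $u(\cdot+k)\ge u$ a.e.

*Step 2: the width.* Take $z\in\Gamma$. By Lemma 3.2 there are points $z^\pm\in\Omega^\pm\cap B_{R_0}(z)$. The ball $B_{\rho_0}(z^+)$ contains a period cell. Hence every $x$ with $\omega\cdot(x-z)>R_0+\rho_0$ can be written as $x'+k$, with $x'\in B_{\rho_0}(z^+)$, $k\in\mathbb Z^n$ and $\omega\cdot k>0$.

By Step 1, $u\ge1-\kappa$ a.e. in this half-space. The opposite half-space is treated in the same way. ∎

*Proof of Theorem 1.2.* The function $u$ is not constant, so $\Gamma\neq\varnothing$. Let $a\in(0,1)$ and let $R$ be large.

If some $x\in B_R\setminus\Omega^-$ had $\omega\cdot x\le-aR/2$, Lemma 3.2 would give a ball of radius $c_0aR/2$ in $B_{2R}$ on which $|u-\operatorname{sign}(\omega\cdot x)|\ge1$. The hypothesis excludes this for a sequence of radii tending to infinity. For the same radii, every $y\in B_R\setminus\Omega^+$ has $\omega\cdot y<aR/2$. Thus (5.1) holds, and Proposition 5.1 applies. ∎

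## 6. Area estimate for the interface

We begin with a compactness observation. Let $u_j$ be minimizers with the same universal data, let $z_j\in\mathbb R^n$, and let $r_j\to\infty$. Along a subsequence, the sets $r_j^{-1}\big((\mathb{R}^n\setminus\Omega_j^\mp)-z_j\big)$ converge in the Kuratowski sense to closed sets $F^\pm$. Put $G^\pm=\mathbb R^n\setminus F^\mp$.

Every compact subset of $G^\pm$ lies in $r_j^{-1}(\Omega_j^\pm-z_j)$ for large $j$. Together with Lemma 3.2, this gives

$$
F^\pm=\overline{G^\pm}.\tag{6.1}
$$

**Lemma 6.1.** *For each $a>0$ there are $c_a,r_a>0$, depending only on $a$ and universal constants, with the following property. If $r\ge r_a$ and a minimizer $u$ is not $a$-flat in $B_r(z)$, then at least $c_ar^n$ vectors $k\in\mathbb Z^n\cap B_{3r}$ satisfy*

$$
I(w^k_+1_{B_{3r}(z)},w^k_-)\ge c_ar^{n-s}.
$$

*Proof.* We claim that there is $\delta=\delta(a)\in(0,1)$ such that, for large $r$, we can find $x_1,x_2\in B_{2r}(z)$ with

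$$
B_{\delta r}(x_1)\cup B_{\delta r}(x_2)\ \text{ in one phase},\qquad B_{\delta r}\big(\tfrac{x_1+x_2}2\big)\ \text{ in the other}.\tag{6.2}
$$

Otherwise there are $u_j$, $z_j$ and $r_j\to\infty$ such that $u_j$ is not $a$-flat in $B_{r_j}(z_j)$ and (6.2) fails for $\delta=1/j$. Pass to the limit as above.

Suppose two points of $F^+\cap B_2$ had their midpoint in $G^-$. By (6.1) we could move them slightly into $G^+$, and obtain (6.2) for large $j$. So the relatively closed set $F^+\cap B_2$ is convex. The same holds for $F^-\cap B_2$.

By (6.1), each of these sets is empty or has interior points, and the interior of $F^-$ does not meet $F^+$. By the separation theorem there is $\omega\in S^{n-1}$ with $\omega\cdot(y-x)\le0$ for all $x\in F^+\cap B_2$ and $y\in F^-\cap B_2$. Then $u_j$ is $a$-flat in $B_{r_j}(z_j)$ for large $j$, a contradiction.

Now take any $k\in\mathbb Z^n$ within distance $\delta r/2$ of $(x_2-x_1)/2$. On the balls of radius $\delta r/2$ about $x_1$ and about the midpoint, $|w^k|\ge1$ with opposite signs. The lemma follows from (H1). ∎

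**Proposition 6.2.** *Let $u$ be a minimizer, $z\in\mathbb R^n$ and $1\le r\le R$. Then $\Gamma\cap B_R(z)$ can be covered by $C(R/r)^{n-1}$ cubes of side $r$. Moreover,*

$$
\int_{B_R(z)}|w^k|\le C|k|R^{n-1}\qquad\text{for all }k\in\mathbb Z^n.\tag{6.3}
$$

*Proof.* We may assume that $r$ and $R$ are powers of two with $r_*\le r\le R$, where $r_*$ is a large universal power of two. Let $\eta=\eta_{z,R}$, and let $\mathcal Q_r$ be the family of dyadic cubes of side $r$ that meet $\Gamma$.

A cube $Q\in\mathcal Q_r$ with centre $z_Q$ is *good* if $u$ is $a_0$-flat in $B_{\rho_0r}(z_Q)$, and *bad* otherwise. Set

$$
\mathcal A(r)=r^{n-1}\sum_{Q\in\mathcal Q_r}\eta(z_Q),
$$

and let $\mathcal A_b(r)$ be the same sum over the bad cubes. Trivially, $\mathcal A(r)\le CR^n/r$.

*Step 1: bad cubes are rare.* If $|k|\le3\rho_0r$, then $N_k$ lies within distance $Cr$ of $\Gamma$. So (2.5) and (2.6) give

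$$
I(\eta w^k_+,w^k_-)\le CR^{-s}\int_{N_k}\eta\le CR^{-s}\,r\mathcal A(r).
$$

Sum over these $k$, of which there are at most $Cr^n$, and apply Lemma 6.1 to each bad cube. The balls $B_{3\rho_0r}(z_Q)$ have bounded overlap, and $\eta$ is comparable to $\eta(z_Q)$ on each. We find $r^{n-s}\sum_{Q\text{ bad}}\eta(z_Q)\le CR^{-s}r\mathcal A(r)$, that is,

$$
\mathcal A_b(r)\le C(r/R)^s\mathcal A(r).\tag{6.4}
$$

*Step 2: counting.* Let $Q'\in\mathcal Q_{r'}$ be good. By Theorem 1.1 there is $\omega$ such that

$$
|\omega\cdot(x-y)|\le\tfrac14|x-y|+\ell_0\qquad\text{for }x,y\in\Gamma\cap Q'.
$$

Hence $Q'$ contains at most $C(r'/r)^{n-1}$ cubes of $\mathcal Q_r$.

Each good cube of $\mathcal Q_r$ lies in a maximal good cube of side at most $R$. This maximal cube either has side $R$ or has a bad parent. Therefore, by (6.4), summing over dyadic $r'$,

$$
\mathcal A(r)\le CR^{n-1}+C\sum_{r\le r'\le R}(r'/R)^s\mathcal A(r').
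$$

Let $\mathcal A^*=\max_{r_*\le r\le R}\mathcal A(r)<\infty$. For a small universal $\sigma$, the terms with $r'\le\sigma R$ contribute at most $\mathcal A^*/2$. The others contribute at most $CR^{n-1}$, by the trivial bound. Thus $\mathcal A^*\le CR^{n-1}$, which proves the first assertion.

If $|k|=1$, then (2.6) gives $\int\eta w^k_+\le C\int_{N_k}\eta\le C\mathcal A(r_*)\le CR^{n-1}$. Since $w^k_-$ is a translate of $w^{-k}_+$, (6.3) holds for unit vectors. The general case follows by telescoping. ∎

## 7. Proof of Theorem 1.3 and Corollary 1.4

Let $n=2$. Suppose that $0\le f\le2$ and that $\int_{B_r(z)}f\le Mr$ for all $z$ and all $r\ge1$. Since $0<s<1$, a dyadic decomposition gives

$$
\sup_x\int K(x,y)|x-y|f(y)\,dy\le C(1+M).
$$

The set of $t$ for which $x\in B_t$ and $y\notin B_t$ has length at most $|x-y|$. Averaging over $t\in(R,2R)$, we therefore find such a $t$ with

$$
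I(f1_{B_t},f1_{B_t^c})\le\frac{C(1+M)}R\int_{B_{2R}}f.\tag{7.1}
$$

**Lemma 7.1.** *Every minimizer in the plane satisfies $I(w^k_+,w^k_-)\le C|k|$ for all $k\in\mathbb Z^2$.*

*Proof.* Join $k_0=0$ to $k_m=k$ by $m\le2|k|$ unit lattice steps. Put $u_i=u(\cdot+k_i)$ and $g_i=u_i-u_{i-1}$. By (6.3) and (7.1), there are arbitrarily large balls $B$ centred at the origin with

$$
I(|g_i|1_B,|g_i|1_{B^c})\le C_3,\tag{7.2}
$$

where $C_3$ is universal.

Fix $\rho>0$. By descending induction on $i$, we construct admissible $v_i\in\mathcal H$ such that $v_i=u_m$ in $B_\rho$, the difference $v_i-u_i$ has bounded support, and

$$
\mathcal E(v_i)-\mathcal E(u_i)\le(C_3+1)(m-i).
$$

Start with $v_m=u_m$. Given $v_i$, let $\phi=v_i-u_i$, and take $B$ as in (7.2) containing $B_\rho$ and the support of $\phi$. Define

$$
\tilde u=u_{i-1}+g_i1_B,\qquad v_{i-1}=\tilde u+\phi.
$$

Thus $v_{i-1}=v_i$ in $B$ and $v_{i-1}=u_{i-1}$ outside. By (2.3) and the minimality of $u_i$, we have $\mathcal E(\tilde u)-\mathcal E(u_{i-1})\le C_3$. Since $\tilde u-u_i=-g_i1_{B^c}$,

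$$
\mathcal E(v_{i-1})-\mathcal E(\tilde u)=\mathcal E(v_i)-\mathcal E(u_i)+I(g_i1_{B^c},\phi).
$$

The last term is at most $1$ if $B$ is large enough. This completes the induction.

Now let $g=u-v_0$, which has bounded support. By (2.3) and the minimality of $u$,

$$
I(g_+,g_-)=[\mathcal E(u)-\mathcal E(u-g_+)]+[\mathcal E(v_0)-\mathcal E(v_0+g_+)]\le\mathcal E(v_0)-\mathcal E(u)\le Cm.
$$

Since $g=w^k$ in $B_\rho$, the lemma follows by letting $\rho\to\infty$. ∎

*Proof of Theorem 1.3.* As $u\not\equiv\pm1$, we have $\Gamma\neq\varnothing$.

*Step 1: flatness at infinity.* If $r\ge r_a$ and $u$ is not $a$-flat in $B_r$, Lemmas 6.1 and 7.1 give $c_ar^{2-s}\le Cr$. Since $s<1$, this fails for large $r$.

Hence there are $R_j\to\infty$ and $\omega_j\in S^1$ such that $u$ is $(\omega_j,0,R_j/j)$-ordered in $B_{R_j}$. Any limit point $\omega$ of the $\omega_j$ satisfies (5.1). By Proposition 5.1, $u$ is planelike with universal width, and $w^k$ has a sign whenever $\omega\cdot k\ne0$.

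*Step 2: translations parallel to the interface.* Let $k\neq0$, $\omega\cdot k=0$ and $w=w^k$. In this step constants may depend on $k$. The set $N_k$ lies in a strip $\Sigma$ parallel to $k$. For $L\in\mathbb N$, divide $\Sigma$ into the boxes

$$
T_j=\Sigma\cap\{jL|k|^2\le x\cdot k<(j+1)L|k|^2\},\qquad j\in\mathbb Z.
$$

We have $\big|\int_{T_j}w\big|\le|T_j\triangle(T_j+k)|\le C$, independently of $L$. On the other hand, Lemma 7.1 gives

$$
\Big(\int_{T_j}w_+\Big)\Big(\int_{T_j}w_-\Big)\le C_L\,I(w_+1_{T_j},w_-)\longrightarrow0\qquad\text{as }|j|\to\infty.
$$

Thus $\limsup_{|j|\to\infty}\int_{T_j}|w|\le C$. Since $L$ is arbitrary, $\int_{\Sigma\cap B_R}|w|=o(R)$ as $R\to\infty$. By (2.6),

$$
\int_{B_R}w_+\le C\int_\Sigma\eta_{0,R}|w|\le C\sum_{i\ge0}2^{-i(2+s)}\int_{\Sigma\cap B_{2^iR}}|w|=o(R).
$$

Apply (7.1) to $f=w_+$, which is allowed by (6.3). Then (2.4) shows that $I(w_+1_{B_R},w_-)\to0$ as $R\to\infty$. Hence $I(w_+,w_-)=0$. Since $K>0$ off the diagonal, $w$ has a sign. ∎

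*Proof of Corollary 1.4.* Let $u$ be a nonconstant ground state. By the preceding proof there is $\omega$ such that $u(y)\ge u(x)$ whenever $\omega\cdot(y-x)>0$. So $u=\operatorname{sign}(\omega\cdot x-b)$ off the line $\{\omega\cdot x=b\}$, where $b=\sup\{\omega\cdot x:u(x)=-1\}$.

The sites on this line are either at most one in number, or form a coset of $\mathbb Zk$ for some $k$. In the second case $u$ is monotone along the line, because $w^k$ has a sign.

The converse is the standard calibration argument. Choose $\tau\perp\omega$, $\tau\neq0$, so that $u$ is nondecreasing along the line in the direction $\tau$. Let $\zeta(z)=\pm1$ be the lexicographic sign of $(\omega\cdot z,\tau\cdot z)$. For every spin configuration $v$ and $x\neq y$,

$$
\tfrac14|v(x)-v(y)|^2\ge\tfrac12\zeta(x-y)(v(x)-v(y)),
$$

with equality when $v=u$. If $v-u$ has finite support, it follows that

$$
\mathcal E(v)-\mathcal E(u)\ge\sum_x(v-u)(x)\sum_{z\neq0}J(z)\zeta(z)=0,
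$$

because $J$ is even and $\zeta$ is odd. ∎

## 8. Proof of Theorem 1.5

Write $P_s(E;B)$ for the integral of $|x-y|^{-n-s}$ over the pairs $(x,y)\in E\times E^c$ with at least one point in $B$. Let $u\not\equiv\pm1$ be a minimizer, so that $\Gamma\neq\varnothing$.

Apply the construction of Section 6 with $u_j=u$, $z_j=0$ and $r_j\to\infty$. Then $0\in F^+\cap F^-$, so both $G^+$ and $G^-$ are nonempty. Every point of $F^+\cap F^-$ is a limit of points of $r_j^{-1}\Gamma$. Hence $F^+\cap F^-$ is Lebesgue-null, by Proposition 6.2. We claim that $E=G^+$ minimizes the $s$-perimeter.

Let $\tilde u_j=u(r_j\,\cdot)$, defined on $r_j^{-1}X$, and let $m_j$ be the rescaled measure, normalized so that it converges weakly to Lebesgue measure. By (3.2), $\int|\tilde u_j-(1_E-1_{E^c})|\,dm_j\to0$ on bounded sets. Since $A$ is periodic in each variable, the measures $A(r_jx,r_jy)\,dm_j(x)\,dm_j(y)$ converge weakly to $\bar A\,dx\,dy$, where $\bar A>0$ is the mean of $A$.

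Fix a ball $B$ and a smooth bounded open set $D$. Let $v_j=1_D-1_{D^c}$ in $B$ and $v_j=\tilde u_j$ outside, and put $E'=(D\cap B)\cup(E\setminus B)$. We compare the rescaled energies of $\tilde u_j$ and $v_j$ in $B$. For fixed $\tau\in(0,1)$:

* The interactions with $|x-y|>\tau$ converge to $2\bar A$ times the corresponding parts of $P_s(E;B)$ and $P_s(E';B)$.
* The rest of the energy of $\tilde u_j$ is nonnegative.
* The potential energy of $v_j$ in $B$ vanishes. Its interactions with $|x-y|\le\tau$ come only from pairs separated by $\partial D$ or $\partial B$, so they total at most $C_{D,B}\tau^{1-s}$.

Letting $j\to\infty$ and then $\tau\to0$, we obtain $P_s(E;B)\le P_s(E';B)$.

A bounded set of finite $s$-perimeter can be approximated, in measure and in $s$-perimeter, by smooth bounded open sets [L]. Applying this to the part of an arbitrary competitor inside $B$ proves the claim.

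By hypothesis, $E$ is a half-space up to a null set. By (6.1), $F^\pm\subset\{\pm\,\omega\cdot x\ge0\}$ for some $\omega\in S^{n-1}$. Therefore (5.1) holds along the sequence $r_j$, and Proposition 5.1 completes the proof. ∎
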